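\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, tikz, indentfirst}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{titlesec}
\titleformat{\section}[block]{\bfseries\large}{\thesection.}{0.5em}{}
\titleformat{\subsection}[block]{\bfseries}{\thesubsection.}{0.5em}{\centering}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ham}{\mathsf{H}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Orthonormal Strichartz estimates for interacting fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Orthonormal Strichartz estimates bound the density of $N$ free fermions by a smaller power of $N$ than the triangle inequality gives. We show that this gain survives repulsive interactions of any strength. If an antisymmetric wave function of energy $E$ evolves by the $N$-body Schr\"odinger equation on $\R^d$ with a repulsive pair potential, then its one-particle density satisfies
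\begin{equation*}
\int_{\R}\int_{\R^d}\rho(t,x)^{1+\frac3d}\,dxdt\leq C_d\,N^{\frac12+\frac1d}E^{\frac12}.
\end{equation*}
The constant depends only on the dimension, Coulomb and hard-core potentials are allowed, and the estimate is optimal for every $N$. We also prove a version for a gas in a convex container, uniform in the thermodynamic limit, and a version for large solutions of the Hartree and Hartree--Fock equations. The proof combines a virial inequality built on optimal transport with a Lieb--Thirring inequality for a variable metric.
\end{abstract}

\section{Introduction.}
The \textit{orthonormal Strichartz estimates} for the free Schr\"odinger flow on $\R^d$ read
\begin{equation}\label{ons}
\bigg\Vert\sum_j\lambda_j\left|e^{it\Delta}|\nabla|^{-s}f_j\right|^2\bigg\Vert_{L_t^{\frac q2}L_x^{\frac r2}}\lesssim\Vert\lambda\Vert_{\ell^\alpha},\qquad s=\frac d2-\frac dr-\frac2q,
\end{equation}
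where $(f_j)$ ranges over the orthonormal systems in $L^2(\R^d)$. For $\alpha=1$ they follow from the classical estimates \cite{Strichartz,KT}, so the interest lies in $\alpha>1$. Frank--Lewin--Lieb--Seiringer \cite{FLLS} introduced them in order to measure dispersion in large quantum systems. To describe what is known, we define $\alpha_0$ by $d/\alpha_0=2/q+2d/r$ and mark the following points of the $(1/r,1/q)$-plane:
\begin{gather*}
O=(0,0);\quad A=\left(\frac{d-1}{2d+2},\frac{d}{2d+2}\right);\quad B=\left(\frac12,0\right);\quad C=\left(0,\frac12\right);\quad D=\left(\frac{d-2}{2d},\frac12\right);\\
S=\left(\frac{d}{2d+6},\frac{d}{2d+6}\right);\quad T=\left(\frac{d}{2d+4},0\right).
\end{gather*}
A string of letters stands for the convex hull of the corresponding points.

\begin{thm}[\cite{FLLS,FS,BHLNS,Gong1,FLL,Gong2}]\label{known}
\leavevmode
\begin{itemize}
\item[(I).] For $d\geq1$, in the interior of $OAB$, (\ref{ons}) holds exactly when $\alpha\leq\alpha_0$.
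\item[(II).] For $d\geq2$, in the interior of $OCDA$, (\ref{ons}) holds exactly when $\alpha\leq q/2$.
\end{itemize}
\end{thm}

The critical case $\alpha=q/2$ of (II) was obtained for $q=4$ by Gong \cite{Gong1}, and in general by Feng--Lee--Lee \cite{FLL} and Gong \cite{Gong2}. The last boundary cases were settled by Hadama--Toyoshima \cite{HT} and Gong--Hadama--Toyoshima \cite{GHT}. The range of $\alpha$ for free particles is therefore completely understood.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9]
\fill[gray!35!white] (5,0)--(3,0)--(2.5,2.5)--cycle;
\draw[->,dotted] (0,0)--(5.7,0) node[right] {$\frac1r$};
\draw[->,dotted] (0,0)--(0,5.6) node[above] {$\frac1q$};
\draw (0,0)--(5,0)--(1.667,5)--(0,5)--cycle;
\draw (0,0)--(2.5,3.75);
\draw[thick] (5,0)--(3,0)--(2.5,2.5)--cycle;
\fill (0,0) circle (0.05) node[below left] {$O$};
\fill (2.5,3.75) circle (0.05) node[right] {$A$};
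\fill (5,0) circle (0.05) node[below] {$B$};
\fill (0,5) circle (0.05) node[left] {$C$};
\fill (1.667,5) circle (0.05) node[above] {$D$};
\fill (2.5,2.5) circle (0.05) node[left] {$S$};
\fill (3,0) circle (0.05) node[below] {$T$};
\end{tikzpicture}
\caption{The case $d=3$. Theorem \ref{main1} covers the shaded triangle.}
\end{figure}

The physical content of (I) is as follows. Let $\rho$ be the density of $N$ free fermions with total kinetic energy $E$. If $s\leq1/\alpha_0$, then (I) and interpolation in Schatten spaces give
\begin{equation}\label{NE}
\Vert\rho\Vert_{L_t^{\frac q2}L_x^{\frac r2}}\lesssim N^{\frac1{\alpha_0}}\left(\frac EN\right)^s.
\end{equation}
Without orthogonality one has $N$ in place of $N^{1/\alpha_0}$. For $q=\infty$, (\ref{NE}) is conservation of mass at $B$ and the Lieb--Thirring inequality \cite{LT} at $T$. These two bounds are static, and they hold whether or not the particles interact. This paper asks whether the \textit{dispersive} bounds, those with $q<\infty$, also hold for interacting particles.

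The known proofs of (\ref{ons}) use the kernel of a one-particle propagator, and an interacting system has no such propagator. For the mean-field Hartree equation, the free estimates have been applied perturbatively near the vacuum or near an equilibrium. (See, for example, \cite{LS,BHS}.) For the $N$-body equation, Hong \cite{Hong} proved Strichartz estimates for small interactions. For large repulsive interactions one can use the interaction Morawetz estimate of Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. (See also \cite{PV}.) In $\R^3$ it gives $\iint\rho^2\lesssim N^{3/2}E^{1/2}$. This does not see the Pauli principle, and it exceeds the free bound $N^{5/6}E^{1/2}$ by the factor $N^{2/3}$. We are not aware of an earlier estimate of the form (\ref{NE}), with $q<\infty$, for the many-body dynamics.

We call a potential $w$ \textit{repulsive} if $w(x)=w_*(|x|)$ with $w_*:(0,\infty)\to[0,\infty]$ non-increasing. Examples are the Coulomb, Yukawa and Riesz potentials with any positive coupling constant, and hard spheres. Let
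\begin{equation*}
\Ham=-\sum_{k=1}^N\Delta_{x_k}+\sum_{1\leq k<l\leq N}w(x_k-x_l)
\end{equation*}
be the self-adjoint operator defined by its quadratic form on antisymmetric functions. The form domain consists of the antisymmetric $H^1$ functions of finite potential energy, and $\Ham$ acts in the $L^2$ closure of this domain. A \textit{state of energy $E$} is an element $\Psi_0$ of the form domain with $\|\Psi_0\|_{L^2}=1$ and $\langle\Psi_0,\Ham\Psi_0\rangle=E$. We write
\begin{equation*}
\Psi(t)=e^{-it\Ham}\Psi_0;\qquad\rho(t,x)=N\int|\Psi(t,x,x_2,\ldots,x_N)|^2\,dx_2\cdots dx_N.
\end{equation*}
Our main result is the following.

\begin{thm}\label{main1}
Let $d,N\geq1$ and let $w$ be repulsive. Then every state of energy $E$ satisfies
\begin{equation}\label{main}
\int_\R\int_{\R^d}\rho(t,x)^{1+\frac3d}\,dxdt\leq C_d\,N^{\frac12+\frac1d}E^{\frac12}.
\end{equation}
More generally, (\ref{NE}) holds for all $(1/r,1/q)\in BTS$. The constants depend only on $d$.
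\end{thm}

\begin{rem}
The estimate (\ref{main}) is (\ref{NE}) at the point $S$. For $d=3$ it is the free bound $\iint\rho^2\lesssim N^{5/6}E^{1/2}$. In Section 5 we show that it is attained up to a constant, for every $N$, by Coulomb and hard-sphere systems among others. We also show there that $w\geq0$ cannot replace the monotonicity of $w_*$. We do not reach the rest of $OAB$, in particular the segment $(B,A)$ of \cite{FLLS,FS}, and we make no claim in $OCDA$.
\end{rem}

\begin{rem}
Consider the mean-field scaling, with Planck constant $\hbar=N^{-1/d}$, Hamiltonian $-\hbar^2\sum_k\Delta_{x_k}+N^{-1}\sum_{k<l}w(x_k-x_l)$ and energy $Ne$. After a change of the time variable, (\ref{main}) becomes
\begin{equation*}
\int_\R\int_{\R^d}\left(\frac{\rho}{N}\right)^{1+\frac3d}dxdt\leq C_d\sqrt e.
\end{equation*}
This is global in time and uniform in $N$. For $d=3$ the interaction Morawetz bound is larger by $\hbar^{-2}$.
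\end{rem}

A gas at positive density cannot disperse, but the gain of integrability remains.

\begin{thm}\label{main2}
Let $\Omega\subset\R^d$ be open and convex, with $B(0,R_0)\subset\Omega\subset B(0,R_1)$, and define $\Ham$ on $\Omega^N$ with Dirichlet boundary conditions. Let $w$ be repulsive, and suppose that $\ell^\kappa w_*(\ell)$ is non-decreasing in $\ell$ for some $\kappa\geq0$. Then, for every state of energy $E$ and every bounded interval $I$,
\begin{equation*}
\int_I\int_\Omega\rho(t,x)^{1+\frac3d}\,dxdt\leq C_d\,\frac{N^{\frac1d}}{R_0}\left(R_1\sqrt{NE}+(1+\kappa)|I|E\right).
\end{equation*}
\end{thm}

\begin{rem}
Let $\Omega$ be a cube of side $L$, and set $\bar\rho=N/L^d$ and $e=E/L^d$. As soon as $|I|$ exceeds the crossing time $L\sqrt{N/E}$, we obtain
\begin{equation*}
\frac1{|I||\Omega|}\int_I\int_\Omega\rho^{1+\frac3d}\,dxdt\lesssim_{d,\kappa}\bar\rho^{\frac1d}\,e,
\end{equation*}
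uniformly in the thermodynamic limit. For every eigenstate of $\Ham$ this holds without the time average. The Lieb--Thirring inequality controls only the mean of $\rho^{1+2/d}$.
\end{rem}

The same argument gives a nonlinear version of (\ref{ons}) with no smallness assumption. Fix $\vartheta=0$ (Hartree) or $\vartheta=1$ (Hartree--Fock), numbers $\lambda_1,\ldots,\lambda_n\in[0,1]$, and consider
\begin{equation}\label{HF}
i\partial_tu_j=-\Delta u_j+\sum_{k=1}^n\lambda_k\Big((w*|u_k|^2)u_j-\vartheta\big(w*(\overline{u_k}u_j)\big)u_k\Big),\qquad u_j(0)=f_j.
\end{equation}
With $\gamma(x,y)=\sum_j\lambda_ju_j(x)\overline{u_j(y)}$ and $\rho(x)=\gamma(x,x)$, the conserved energy is
\begin{equation*}
E=\sum_j\lambda_j\|\nabla u_j\|_{L^2}^2+\frac12\iint w(x-y)\big(\rho(x)\rho(y)-\vartheta|\gamma(x,y)|^2\big)\,dxdy.
\end{equation*}

\begin{thm}\label{main3}
Let $w\in L^p+L^\infty$ be repulsive, where $\max\{1,d/2\}<p<\infty$. Let $f_1,\ldots,f_n\in H^1(\R^d)$ be orthonormal in $L^2$. Then the global $H^1$ solution of (\ref{HF}) satisfies
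\begin{equation*}
\int_\R\int_{\R^d}\bigg(\sum_j\lambda_j|u_j|^2\bigg)^{1+\frac3d}dxdt\leq C_d\,\|\lambda\|_{\ell^1}^{\frac12+\frac1d}E^{\frac12}.
\end{equation*}
\end{thm}

\begin{rem}
The closest earlier result is classical. Serre \cite{Serre1,Serre2} used optimal transport in space-time to prove his inequality for positive divergence-free tensors. For a gas of mass $M$, energy $E$ and pressure $p$, it gives $\iint\rho^{1/d}p\lesssim M^{1/d}\sqrt{ME}$. Inserting the Thomas--Fermi pressure $p\sim\rho^{1+2/d}$ predicts (\ref{main}). Two things prevent this from being a proof: the quantum stress tensor is not positive, and the Pauli principle gives no pointwise lower bound on it.

We transport the density itself, at each fixed time. For this choice the Monge--Amp\`ere equation gives the quantum stress a favourable sign, by a computation familiar from the regularity theory of optimal transport. (See Kolesnikov \cite{Kol}.) The same computation controls the third derivatives of the transport potential, and they are exactly what is needed to apply the Lieb--Thirring inequality in the metric given by its Hessian. The sign of the interaction term is the one used by Lavine \cite{Lavine} in repulsive $N$-body scattering.
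\end{rem}

Throughout, $X\lesssim Y$ means $X\leq C_dY$, unless a further dependence is indicated. For real matrices we put $P:Q=\sum_{k,l}P_{kl}Q_{kl}$, and inequalities between symmetric matrices are meant in the sense of quadratic forms. Inner products are antilinear in the first variable. A vector field $X$ is \textit{monotone} if $(X(x)-X(y))\cdot(x-y)\geq0$ for all $x,y$.

\section{Reduction to local conservation laws.}
Let $\hh$ be a separable Hilbert space, whose norm we write as $|\cdot|$. For $u:\R^d\to\hh$, the density, current and kinetic stress are
\begin{equation*}
\rho=|u|^2;\qquad J=\Im\langle u,\nabla u\rangle;\qquad\tau_{kl}=\Re\langle\partial_ku,\partial_lu\rangle.
\end{equation*}
If $u_1,u_2,\ldots$ are the coordinates of $u$ in an orthonormal basis of $\hh$, then $\gamma_u=\sum_j|u_j\rangle\langle u_j|$ is an operator on $L^2(\R^d)$ with density $\rho$. Its operator norm is
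\begin{equation*}
\|\gamma_u\|=\sup_{\|\phi\|_{L^2}=1}\left|\int_{\R^d}\phi u\,dx\right|^2.
\end{equation*}
The Pauli principle is the condition $\|\gamma_u\|\leq1$. Multiplying $u$ by a scalar function of modulus at most one does not increase $\|\gamma_u\|$. All three theorems of the introduction come from the next statement.

\begin{thm}\label{abstract}
Let $I$ be a compact interval, and let $u\in C^\infty(I;\mathcal S(\R^d;\hh))$ satisfy $\|\gamma_{u(t)}\|\leq1$ and
\begin{equation}\label{laws}
\partial_t\rho+2\dv J=0;\qquad\partial_tJ+\dv\left(2\tau-\frac12\nabla^2\rho\right)=F+G,
\end{equation}
with $F,G\in C(I;L^1)$. Suppose that $\int X\cdot F(t)\,dx\geq0$ for every $t\in I$ and every bounded smooth monotone vector field $X$. Then, with $N=\int\rho\,dx$,
\begin{equation*}
\int_I\int_{\R^d}\rho^{1+\frac3d}\,dxdt\lesssim N^{\frac1d}\left(\sup_{t\in I}\|J(t)\|_{L^1}+\int_I\|G(t)\|_{L^1}\,dt\right).
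\end{equation*}
\end{thm}

\begin{rem}
If only $\|\gamma_u\|\leq m$, then Theorem \ref{abstract} applies to $u/\sqrt m$, and the right-hand side is multiplied by $m^{2/d}$. This covers fermions with $m$ spin states.
\end{rem}

Theorem \ref{abstract} is proved in Section 3. We first deduce Theorems \ref{main1} and \ref{main2} from it.

\vspace{2ex}

\noindent\textbf{Smooth potentials.} Suppose that $w$ is repulsive, smooth, and bounded together with all its derivatives. Add to $\Ham$ an external potential $\sum_kV(x_k)$, where $V\geq0$ is smooth with bounded derivatives of order two and higher. For a Schwartz state $\Psi_0$ we then have $\Psi\in C^\infty(\R;\mathcal S(\R^{dN}))$. (See \cite{Fujiwara}.) Put
\begin{equation*}
\hh=L^2(\R^{d(N-1)});\qquad u(t,x)=\sqrt N\,\Psi(t,x,\cdot).
\end{equation*}
Then $\gamma_u$ is the one-particle density matrix of $\Psi$, so $\|\gamma_u\|\leq1$ by antisymmetry \cite[Chapter 3]{LiebSeiringer}. Moreover,
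\begin{equation*}
i\partial_tu=-\Delta u+\bigg(V(x)+\sum_{k\geq2}w(x-x_k)+\mathcal K\bigg)u,
\end{equation*}
where $\mathcal K$ is symmetric on $\hh$ and independent of $x$. Differentiating $\rho$ and $J$ gives (\ref{laws}), with
\begin{equation}\label{forces}
F(x)=-\int\nabla w(x-y)\rho_2(x,y)\,dy;\qquad G=-\rho\nabla V.
\end{equation}
Here $\rho_2(x,y)=N(N-1)\int|\Psi(x,y,x_3,\ldots,x_N)|^2dx_3\cdots dx_N$ is non-negative and symmetric. Since $-\nabla w(z)$ is a non-negative multiple of $z$, every bounded monotone $X$ satisfies
\begin{equation}\label{sign}
\int X\cdot F\,dx=-\frac12\iint\big(X(x)-X(y)\big)\cdot\nabla w(x-y)\rho_2(x,y)\,dxdy\geq0.
\end{equation}
So Theorem \ref{abstract} applies. Both potentials are non-negative, hence conservation of energy gives
\begin{equation}\label{current}
\int\frac{|J|^2}{\rho}\,dx\leq\int\tr\tau\,dx\leq E;\qquad\|J\|_{L^1}\leq\sqrt{NE}.
\end{equation}

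\noindent\textbf{Approximation.} For a general repulsive $w$ and $n\geq1$, let $\eta_n$ be a smooth probability density supported in $(1+2^{-n-1},1+2^{-n})$, and set
\begin{equation}\label{wn}
w_n(x)=\int\min\Big\{n,\;w_*\big(\max\{\mu|x|,2^{-n}\}\big)\Big\}\,\eta_n(\mu)\,d\mu.
\end{equation}
Each $w_n$ is repulsive, constant near the origin, smooth, and bounded with all its derivatives. The sequence increases to $w$ almost everywhere. If $\ell^\kappa w_*(\ell)$ is non-decreasing, then $w_n$ inherits this property, that is,
\begin{equation}\label{kappa}
-x\cdot\nabla w_n(x)\leq\kappa w_n(x).
\end{equation}
We will use the monotone convergence theorem for closed forms \cite{Simon}. If the forms of non-negative operators $\Ham_n$ increase to that of $\Ham$, it gives $e^{-it\Ham_n}\Psi_0\to e^{-it\Ham}\Psi_0$ in $L^2$ for every $\Psi_0$ in the form domain of $\Ham$. The densities then converge in $L^1$ at each time. By Fatou's lemma, upper bounds for $\iint\rho^{1+3/d}$ pass to the limit.

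\begin{proof}[Proof of Theorem \ref{main1}]
Let $\Ham_n$ be the Hamiltonian with interaction $w_n$ and $V=0$. For Schwartz states, Theorem \ref{abstract} and (\ref{current}) give (\ref{main}) for $\Ham_n$. Since $w_n$ is bounded, this extends to all antisymmetric $H^1$ states by density and Fatou's lemma. We have $\langle\Psi_0,\Ham_n\Psi_0\rangle\leq E$, so letting $n\to\infty$ proves (\ref{main}).

This is (\ref{NE}) at $S$. At $B$ and $T$, (\ref{NE}) follows from $\int\rho=N$ and the Lieb--Thirring inequality $\int\rho^{1+2/d}\lesssim E$. Both $s$ and $1/\alpha_0$ are affine functions of $(1/r,1/q)$, so H\"older's inequality gives the whole triangle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $h$ be the support function of $\Omega$, so that $R_0\leq h\leq R_1$ on the unit sphere. Choose a smooth non-decreasing $\theta:\R\to[0,\infty)$ which vanishes exactly on $(-\infty,0]$ and equals $z^2$ for $z\geq1$. Define the soft wall
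\begin{equation*}
V_n(x)=n\int_{\mathbb S^{d-1}}\theta\big(x\cdot\omega-h(\omega)\big)\,d\omega.
\end{equation*}
It vanishes exactly on $\overline\Omega$, and $V_n(x)\geq c_\Omega n|x|^2$ for $|x|\geq2R_1$. Wherever the integrand is non-zero we have $x\cdot\omega\geq R_0$, and therefore
\begin{equation*}
R_0|\nabla V_n|\leq x\cdot\nabla V_n.
\end{equation*}
Let $\Ham_n$ have interaction $w_n$ and external potential $V_n$. Its form increases to the Dirichlet form of $\Ham$, because $\Omega^N$ is convex.

Take first a state in $C_c^\infty(\Omega^N)$, of energy $E'$ for $\Ham_n$. Multiply the second equation in (\ref{laws}) by $x$ and integrate. By (\ref{kappa}) and the identity in (\ref{sign}) with $X(x)=x$,
\begin{equation*}
\frac d{dt}\int x\cdot J\,dx=2\int\tr\tau\,dx+\int x\cdot F\,dx-\int\rho\,x\cdot\nabla V_n\,dx\leq(2+\kappa)E'-R_0\|G\|_{L^1}.
\end{equation*}
Also, by (\ref{current}) and $\int V_n\rho\leq E'$,
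\begin{equation*}
\left|\int x\cdot J\,dx\right|^2\leq E'\int|x|^2\rho\,dx\leq E'\left(4R_1^2N+\frac{E'}{c_\Omega n}\right).
\end{equation*}
These two bounds control $\int_I\|G\|_{L^1}dt$, and Theorem \ref{abstract} yields
\begin{equation*}
\int_I\int\rho^{1+\frac3d}\,dxdt\lesssim\frac{N^{\frac1d}}{R_0}\left(\sqrt{E'}\left(R_1^2N+\frac{E'}{c_\Omega n}\right)^{\frac12}+(1+\kappa)|I|E'\right).
\end{equation*}
By density this holds for all antisymmetric states in $H_0^1(\Omega^N)$. For the given state we have $E'\leq E$, and we let $n\to\infty$.
\end{proof}

\section{A proof of Theorem \ref{abstract} using optimal transport.}
Let $\beta(x)=c(1+|x|^2)^{-(d+2)/2}$, with $c$ chosen so that $\|\beta\|_{L^2}=1$. We call $u:\R^d\to\hh$ \textit{regular} if it is smooth, $|u|/\beta$ is bounded below by a positive constant, and $u$ and each of its derivatives are bounded by a multiple of $\beta$. In that case $\rho$ has a finite second moment and $\nabla^2\log\rho$ is bounded. The \textit{internal stress} of a regular $u$ is
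\begin{equation*}
\sigma=4\left(\tau-\frac{J\otimes J}{\rho}\right)-\nabla^2\rho.
\end{equation*}
Both $\sigma$ and $\nabla\sigma$ are bounded by a multiple of $\beta^2$.

On the open unit ball $\mathbb B$, fix the probability measure
\begin{equation*}
d\nu=e^{-U(y)}dy;\qquad U(y)=-2\log(1-|y|^2)+\text{constant}.
\end{equation*}
With $\delta=1-|y|^2$ we have $\nabla U=4y/\delta$ and $\nabla^2U=4\,\mathrm{Id}/\delta+8\,y\otimes y/\delta^2$. Hence
\begin{equation}\label{barrier}
\nabla U\otimes\nabla U\leq2\nabla^2U.
\end{equation}
In Subsection 3.1 we reduce Theorem \ref{abstract} to an inequality at a fixed time. In Subsections 3.2 and 3.3 we prove that inequality.

\subsection{The transport functional.}
Let $u$ be regular and $N=\int\rho$. By Brenier's theorem \cite{Brenier}, there is a convex function $\Phi$ whose gradient pushes $\rho\,dx$ forward to $N\nu$, and
\begin{equation}\label{corr}
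\mathcal C[\rho]:=\sup_\pi\int x\cdot y\,d\pi(x,y)=\int x\cdot\nabla\Phi(x)\,\rho(x)\,dx,
\end{equation}
where $\pi$ runs over the measures with marginals $\rho\,dx$ and $N\nu$. We write $H=\nabla^2\Phi$. The next lemma collects standard regularity facts.

\begin{lem}\label{reg}
The map $\nabla\Phi$ is a smooth diffeomorphism from $\R^d$ onto $\mathbb B$. The matrix $H$ is positive definite and bounded, and
\begin{equation}\label{MA}
\rho=Ne^{-U(\nabla\Phi)}\det H.
\end{equation}
In particular, $\det H\gtrsim\rho/N$.
\end{lem}

\begin{proof}
We use Caffarelli's contraction theorem \cite{Caf2} in the form of \cite{CP}. If $e^{-U_1}$ and $e^{-U_2}$ are smooth probability densities on $\R^d$ with $\nabla^2U_1\leq\Lambda$ and $\nabla^2U_2\geq1$, then the Brenier map from the first to the second is $\sqrt\Lambda$-Lipschitz. We take $e^{-U_1}=\rho/N$ and $U_2=2\sum_{k=1}^n|y|^{2k}/k+\text{constant}$. As $n\to\infty$ these targets converge to $\nu$, and the Brenier maps converge in measure \cite[Corollary 5.23]{Villani}. So $\nabla\Phi$ is Lipschitz.

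The equation (\ref{MA}) holds almost everywhere \cite{McCann}, and $e^{-U}$ is bounded. Thus $\det H\gtrsim\rho/N$, and $H$ is bounded below on compact sets. It follows that $\nabla\Phi$ is a homeomorphism onto an open set, which must be a dense subset of $\mathbb B$. The Legendre transform of $\Phi$ is finite on the convex hull of this set, which is $\mathbb B$. It therefore has a subgradient at each point of $\mathbb B$, so $\nabla\Phi$ is onto.

Now $\Phi$ is a strictly convex solution of a Monge--Amp\`ere equation whose right-hand side is positive and locally Lipschitz. By \cite{Caf1} its Hessian is locally H\"older continuous, and Schauder theory shows that it is smooth.
\end{proof}

The following inequality is the heart of the paper.

\begin{lem}\label{static}
If $u$ is regular and $\|\gamma_u\|\leq2$, then
\begin{equation*}
-\int\nabla\Phi\cdot\dv\sigma\,dx\gtrsim N^{-\frac1d}\int\rho^{1+\frac3d}\,dx.
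\end{equation*}
\end{lem}

We postpone its proof and show that it implies Theorem \ref{abstract}. The idea is to bound the second time derivative of $\mathcal C[\rho(t)]$ from below. As in the proof that the squared Wasserstein distance is semiconcave \cite[Section 7.3]{AGS}, we use a competitor in (\ref{corr}), so that $\Phi$ is never differentiated in time.

\begin{proof}[Proof of Theorem \ref{abstract}]
For $0<\varepsilon<1$, consider $\widetilde u=(u,\varepsilon\beta)$, with values in $\hh\oplus\mathbb C$. It is regular, uniformly for $t\in I$, and $\|\gamma_{\widetilde u}\|\leq2$. Its density is $\rho+\varepsilon^2\beta^2$ and its current is $J$. It satisfies (\ref{laws}) with the same $F$, and with $G$ replaced by
\begin{equation*}
G+\varepsilon^2\dv\left(2\nabla\beta\otimes\nabla\beta-\frac12\nabla^2(\beta^2)\right).
\end{equation*}
The added term is $O(\varepsilon^2)$ in $L^1$. It is thus enough to prove the estimate for $\widetilde u$, with a constant independent of $\varepsilon$. We drop the tilde.

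The velocity $v=2J/\rho$ is smooth on $I\times\R^d$ and bounded with all its derivatives. In terms of $v$, the equations (\ref{laws}) read
\begin{equation}\label{Euler}
\partial_t\rho+\dv(\rho v)=0;\qquad\rho(\partial_tv+v\cdot\nabla v)=-\dv\sigma+2F+2G.
\end{equation}
Fix $t_0\in I$, and let $\Phi$ be the potential associated with $\rho(t_0)$. Let $Y_t$ be the flow of $v$ with $Y_{t_0}(x)=x$. It pushes $\rho(t_0)dx$ forward to $\rho(t)dx$. Define
\begin{equation*}
\mathcal C(t)=\mathcal C[\rho(t)];\qquad\mathcal C_{t_0}(t)=\int Y_t(x)\cdot\nabla\Phi(x)\,\rho(t_0,x)\,dx.
\end{equation*}
The image of $\rho(t_0)dx$ under $(Y_t,\nabla\Phi)$ is a competitor in (\ref{corr}) at time $t$. Hence $\mathcal C_{t_0}\leq\mathcal C$, with equality at $t_0$. The function $\mathcal C_{t_0}$ is smooth, and $|\nabla\Phi|\leq1$ gives $|\mathcal C_{t_0}'(t)|\leq2\|J(t)\|_{L^1}$. Since $\mathcal C=\sup_{t_0}\mathcal C_{t_0}$, it follows that
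\begin{equation}\label{lip}
\operatorname{Lip}(\mathcal C)\leq2\sup_{t\in I}\|J(t)\|_{L^1}.
\end{equation}
The field $\nabla\Phi$ is bounded, smooth and monotone. So (\ref{Euler}), the hypothesis on $F$ and Lemma \ref{static} give
\begin{equation*}
\mathcal C_{t_0}''(t_0)=\int\nabla\Phi\cdot(-\dv\sigma+2F+2G)\,dx\geq g(t_0),
\end{equation*}
where $g$ is the continuous function
\begin{equation*}
g(t)=c_dN^{-\frac1d}\int\rho(t,x)^{1+\frac3d}\,dx-2\|G(t)\|_{L^1}.
\end{equation*}

Choose $K$ with $K''=g$. We claim that $\mathcal C-K$ is convex. Otherwise, for some $\eta>0$ and some affine function $l$, the function $\mathcal C-K+\eta t^2-l$ would have a local maximum at an interior point $t_0$. Then $\mathcal C_{t_0}-K+\eta t^2-l$ would also have a local maximum at $t_0$. This is impossible, since its second derivative there is at least $2\eta$.

Comparing the one-sided derivatives of $\mathcal C-K$ at the two ends of $I$, we obtain $\int_Ig\,dt\leq2\operatorname{Lip}(\mathcal C)$. Together with (\ref{lip}), this is the desired estimate.
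\end{proof}

\subsection{The quantum pressure.}
The stress $\sigma$ splits as
\begin{equation}\label{split}
\sigma=4P-\rho\nabla^2\log\rho;\qquad P=\tau-\frac{J\otimes J}{\rho}-\frac{\nabla\rho\otimes\nabla\rho}{4\rho}.
\end{equation}
For a unit vector $e$ we have $\langle u,\partial_eu\rangle=\frac12\partial_e\rho+ie\cdot J$. The Cauchy--Schwarz inequality therefore gives $P\geq0$. The quantum pressure $-\rho\nabla^2\log\rho$ has no sign, but its pairing with $H$ does. To state this, we introduce the matrix
\begin{equation}\label{Gamma}
\Gamma_{kl}=\tr\left(H^{-1}\partial_kH\,H^{-1}\partial_lH\right),
\end{equation}
which is a Gram matrix and hence non-negative. We abbreviate $U'=(\nabla U)(\nabla\Phi)$ and $U''=(\nabla^2U)(\nabla\Phi)$.

\begin{lem}\label{quantum}
If $u$ is regular, then
\begin{equation*}
-\int\rho\,H:\nabla^2\log\rho\,dx\geq\int\rho\left(H:\Gamma+\tr(H^3U'')\right)dx.
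\end{equation*}
\end{lem}

\begin{proof}
Let $H^{ab}$ denote the entries of $H^{-1}$, and sum over repeated indices. The cofactor matrix $(\det H)H^{-1}$ of a Hessian is divergence-free. Together with (\ref{MA}), this shows that
\begin{equation}\label{L}
\mathcal L\phi:=H^{ab}\partial_a\partial_b\phi-U'\cdot\nabla\phi=\frac1\rho\,\partial_a\left(\rho H^{ab}\partial_b\phi\right).
\end{equation}
Take the logarithm of (\ref{MA}) and differentiate twice. Since the derivatives of $\Phi$ are symmetric in their indices, we find
\begin{align}
\partial_k\log\rho&=\tr(H^{-1}\partial_kH)-(HU')_k;\label{first}\\
\partial_k\partial_l\log\rho&=\mathcal LH_{kl}-\Gamma_{kl}-(HU''H)_{kl}.\notag
\end{align}
Consequently,
\begin{equation}\label{identity}
-H:\nabla^2\log\rho=H:\Gamma+\tr(H^3U'')-H_{kl}\mathcal LH_{kl}.
\end{equation}

Choose $\chi\in C_c^\infty(\mathbb B)$ with $0\leq\chi\leq1$, $\chi=1$ for $|y|\leq1-\eta$, and $|\nabla\chi|\lesssim1/\eta$. By Lemma \ref{reg}, the function $\zeta=\chi(\nabla\Phi)$ is smooth and compactly supported. Using (\ref{L}), we integrate by parts and obtain
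\begin{align*}
-\int\zeta^2\rho\,H_{kl}\mathcal LH_{kl}\,dx&=\int\rho\,H^{ab}\partial_a(\zeta H_{kl})\partial_b(\zeta H_{kl})\,dx-\int\rho\,(H:H)\,H^{ab}\partial_a\zeta\,\partial_b\zeta\,dx\\
&\geq-\int\rho\,(H:H)\,H^{ab}\partial_a\zeta\,\partial_b\zeta\,dx.
\end{align*}
Here $\nabla\zeta=H(\nabla\chi)(\nabla\Phi)$, so that $H^{ab}\partial_a\zeta\,\partial_b\zeta=\nabla\chi\cdot H\nabla\chi$. The last integral is therefore bounded by a constant times
\begin{equation*}
N\|H\|_{L^\infty}^3\,\eta^{-2}\,\nu(\{|y|>1-\eta\})\lesssim N\|H\|_{L^\infty}^3\,\eta.
\end{equation*}
Now multiply (\ref{identity}) by $\zeta^2\rho$, integrate, and let $\eta\to0$. On the left we use dominated convergence, since $H$ and $\nabla^2\log\rho$ are bounded. For the two non-negative terms on the right we use Fatou's lemma.
\end{proof}

\subsection{A Lieb--Thirring inequality for a variable metric.}
For a smooth real vector field $\xi$ and a function $z:\R^d\to\hh$, put
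\begin{equation*}
\tau^\xi_{kl}(z)=\Re\big\langle(\partial_k-i\xi_k)z,(\partial_l-i\xi_l)z\big\rangle.
\end{equation*}
The Lieb--Thirring inequality holds with a magnetic field, and its constant does not depend on the field \cite[Chapter 4]{LiebSeiringer}. That is, for $z\in L^2(\R^d;\hh)$,
\begin{equation*}
\int|z|^{2+\frac4d}\,dx\lesssim\|\gamma_z\|^{\frac2d}\int\tr\tau^\xi(z)\,dx.
\end{equation*}
A linear change of variables of determinant one shows that every constant positive definite matrix $M$ satisfies
\begin{equation}\label{affine}
(\det M)^{\frac1d}\int|z|^{2+\frac4d}\,dx\lesssim\|\gamma_z\|^{\frac2d}\int M:\tau^\xi(z)\,dx.
\end{equation}
We need $M$ to depend on $x$, with no bound on its eccentricity. The price turns out to be the term $H:\Gamma$ which Lemma \ref{quantum} provides.

\begin{lem}\label{variable}
Let $H$ be any smooth field of positive definite matrices on $\R^d$, and define $\Gamma$ by (\ref{Gamma}). If $u\in L^2(\R^d;\hh)$ is smooth and $\|\gamma_u\|\leq2$, then
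\begin{equation*}
\int(\det H)^{\frac1d}\rho^{1+\frac2d}\,dx\lesssim\int H:\left(\tau^\xi(u)+\rho\,\Gamma\right)dx.
\end{equation*}
\end{lem}

\begin{proof}
We localise according to the value of $H$. Give the cone $\mathcal P$ of positive definite matrices the Riemannian metric $\tr(M^{-1}dM\,M^{-1}dM)$. The group $GL_d(\R)$ acts transitively on $\mathcal P$ by isometries. Two points $M,M'$ at distance at most $2$ satisfy $e^{-2}M\leq M'\leq e^2M$.

Let $(M_m)$ be a maximal $1$-separated subset of $\mathcal P$. The closed balls of radius $1$ around these points cover $\mathcal P$. By homogeneity and a comparison of volumes, the balls of radius $2$ have overlap bounded in terms of $d$. Translating one bump function by the group and normalising, we obtain smooth functions $\psi_m\geq0$, supported in the balls of radius $2$, with
\begin{equation*}
\sum_m\psi_m^2=1;\qquad\sum_m|d\psi_m|^2\lesssim1;\qquad\sum_m\psi_m^{2+\frac4d}\gtrsim1.
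\end{equation*}
Set $\chi_m(x)=\psi_m(H(x))$. The matrix $\Gamma$ is the pull-back of the metric of $\mathcal P$ under the map $H$, so $\sum_m\nabla\chi_m\otimes\nabla\chi_m\lesssim\Gamma$. Since $\sum_m\chi_m\nabla\chi_m=0$, we have
\begin{equation*}
\sum_m\tau^\xi(\chi_mu)=\tau^\xi(u)+\rho\sum_m\nabla\chi_m\otimes\nabla\chi_m\lesssim\tau^\xi(u)+\rho\,\Gamma.
\end{equation*}
On the support of $\chi_m$, the matrices $H$ and $M_m$ are comparable. Also $\|\gamma_{\chi_mu}\|\leq2$. Applying (\ref{affine}) to each $\chi_mu$, we conclude that
\begin{align*}
\int(\det H)^{\frac1d}\rho^{1+\frac2d}\,dx&\lesssim\sum_m(\det M_m)^{\frac1d}\int|\chi_mu|^{2+\frac4d}\,dx\\
&\lesssim\sum_m\int H:\tau^\xi(\chi_mu)\,dx\lesssim\int H:\left(\tau^\xi(u)+\rho\,\Gamma\right)dx.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{static}]
We may integrate by parts, because $\nabla\Phi$ and $H$ are bounded while $\sigma$ and $\nabla\sigma$ are integrable. By (\ref{split}) and Lemma \ref{quantum},
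\begin{equation}\label{lower}
-\int\nabla\Phi\cdot\dv\sigma\,dx=\int H:\sigma\,dx\geq\int\left(4H:P+\rho\,H:\Gamma+\rho\tr(H^3U'')\right)dx.
\end{equation}
All three terms on the right are non-negative. Choose the gauge $\xi=J/\rho$. Then
\begin{equation*}
\tau^\xi(u)=\tau-\frac{J\otimes J}{\rho}=P+\frac\rho4\,\nabla\log\rho\otimes\nabla\log\rho.
\end{equation*}
We estimate the last term using (\ref{first}). For each unit vector $e$, the Cauchy--Schwarz inequality for the symmetric matrix $H^{-1/2}(\partial_eH)H^{-1/2}$ gives $(\tr(H^{-1}\partial_eH))^2\leq d\,e\cdot\Gamma e$. By (\ref{barrier}), we also have $HU'\cdot H(HU')=U'\cdot H^3U'\leq2\tr(H^3U'')$. Hence
\begin{equation*}
H:(\nabla\log\rho\otimes\nabla\log\rho)\leq2d\,H:\Gamma+4\tr(H^3U'').
\end{equation*}
So the right-hand side of (\ref{lower}) controls $\int H:(\tau^\xi(u)+\rho\,\Gamma)\,dx$. Lemma \ref{variable} and the bound $\det H\gtrsim\rho/N$ now yield
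\begin{equation*}
-\int\nabla\Phi\cdot\dv\sigma\,dx\gtrsim\int(\det H)^{\frac1d}\rho^{1+\frac2d}\,dx\gtrsim N^{-\frac1d}\int\rho^{1+\frac3d}\,dx.\qedhere
\end{equation*}
\end{proof}

This completes the proofs of Theorem \ref{abstract}, Theorem \ref{main1} and Theorem \ref{main2}.

\section{The Hartree and Hartree--Fock equations: Proof of Theorem \ref{main3}.}
Suppose first that the $f_j$ are Schwartz functions, and that $w$ is smooth and bounded with all its derivatives. Then the solution is smooth in time with values in the Schwartz class. All the $u_j$ solve one linear equation with a symmetric generator, so they remain orthonormal. Thus $u=(\sqrt{\lambda_j}u_j)_j$, with values in $\hh=\mathbb C^n$, satisfies $\|\gamma_u\|\leq1$ and $\int\rho=\|\lambda\|_{\ell^1}$.

A term $Z$ added to the equation $i\partial_tu=-\Delta u$ contributes $2\Im\langle u,Z\rangle$ to $\partial_t\rho$, and $\Re(\langle Z,\nabla u\rangle-\langle u,\nabla Z\rangle)$ to $\partial_tJ$. For the direct term $Z=(w*\rho)u$, these are $0$ and $-\rho\nabla w*\rho$. For the exchange term
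\begin{equation*}
Z(x)=-\vartheta\int w(x-y)\gamma(x,y)u(y)\,dy,
\end{equation*}
they are $0$ and $\vartheta\int\nabla w(x-y)|\gamma(x,y)|^2dy$. Therefore (\ref{laws}) holds with $G=0$, and with $F$ given by (\ref{forces}) for
\begin{equation*}
\rho_2(x,y)=\rho(x)\rho(y)-\vartheta|\gamma(x,y)|^2.
\end{equation*}
This function is symmetric, and it is non-negative by the Cauchy--Schwarz inequality. So (\ref{sign}) and (\ref{current}) remain valid, and Theorem \ref{abstract} gives the claim.

We turn to the general case. Since $H^1\subset L^{2p'}$, the inequalities of Young and H\"older show that
\begin{equation*}
\|(w*(\bar ab))c\|_{L^2}\lesssim_{p}\|w\|_{L^p+L^\infty}\|a\|_{H^1}\|b\|_{H^1}\|c\|_{L^2},
\end{equation*}
and that the $L^2$ norm may equally be placed on $a$ or on $b$. By the Leibniz rule, the nonlinearity in (\ref{HF}) is a bounded trilinear map on $H^1$, depending linearly and continuously on $w\in L^p+L^\infty$. Picard iteration and the conservation laws then give global $H^1$ solutions. On compact time intervals, they depend continuously on $w$ and on the data.

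The potentials (\ref{wn}) converge to $w$ in $L^p+L^\infty$. Indeed, they converge in $L^p(B(0,R))$ by dominated convergence, while outside this ball $0\leq w-w_n\leq w_*(R)-w_*(\infty)$ for large $n$. By the Gram--Schmidt process, the data are $H^1$ limits of orthonormal Schwartz systems. The energies converge along these approximations, and Fatou's lemma finishes the proof.\qed

\section{Optimality.}
The next proposition applies to the Coulomb potential, to hard spheres, and to every repulsive potential which is $o(|x|^{-2})$ at the origin or at infinity.

\begin{prop}\label{sharp}
Let $w$ be repulsive, with $\inf_{\ell>0}\ell^2w_*(\ell)=0$. For every $N$, there is a state such that
\begin{equation*}
\Vert\rho\Vert_{L_t^{\frac q2}L_x^{\frac r2}}\gtrsim N^{\frac1{\alpha_0}}\left(\frac EN\right)^s\qquad\text{for all }(1/r,1/q)\in BTS.
\end{equation*}
\end{prop}

\begin{proof}
Choose $\ell$ with $N\ell^2w_*(\ell)\leq1$. Take a fixed real bump function supported in the unit ball, rescale it to radius $\ell$, and normalise it in $L^2$. Place copies at $N$ points of $3\ell\mathbb Z^d$, so that all supports lie in a ball $B(0,R)$ with $R\sim N^{1/d}\ell$. Let $\Psi_0$ be their Slater determinant. The kinetic energy is comparable to $N\ell^{-2}$, and the interaction energy is at most $N^2w_*(\ell)\leq N\ell^{-2}$. So $E\sim N\ell^{-2}$.

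Let $0\leq\chi\leq1$ be smooth, equal to one on $B(0,R)$ and supported in $B(0,2R)$, with $|\nabla\chi|\lesssim1/R$. For the potentials $w_n$, the continuity equation and (\ref{current}) give
\begin{equation*}
N-\int\chi\rho(t)\,dx\lesssim\frac{|t|\sqrt{NE}}{R},
\end{equation*}
and this bound passes to the limit. Hence $\int_{B(0,2R)}\rho(t)\,dx\geq N/2$ for $|t|\leq c_dR\ell$. By H\"older's inequality,
\begin{equation*}
\Vert\rho\Vert_{L_t^{\frac q2}L_x^{\frac r2}}\gtrsim(R\ell)^{\frac2q}\,NR^{-d+\frac{2d}r}\sim N^{\frac1{\alpha_0}}\ell^{-2s}.\qedhere
\end{equation*}
\end{proof}

\begin{rem}
Theorem \ref{main1} fails for general $w\geq0$. Let $w=\infty$ for $1\leq|x|\leq2$, and $w=0$ elsewhere. Take the Slater determinant above with $R=1/4$ and $\ell\sim N^{-1/d}$, so that $E\sim N^{1+2/d}$. The particles can never separate by more than a unit distance. Their centre of mass moves freely, and the mean square of the total momentum is at most $E$. So, with probability at least $1/2$, all of them lie in a fixed ball whenever $|t|\leq N/\sqrt E$. The left-hand side of (\ref{main}) is then at least $c_dN^{3/2+2/d}$, whereas the right-hand side is comparable to $N^{1+2/d}$.
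\end{rem}

\end{document}
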